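# Universal Steiner Trees via Perturbed Shortest Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** A spanning tree $T$ of a rooted weighted graph is a $\gamma$-approximate universal Steiner tree (UST) if, for every terminal set, the subtree of $T$ joining the terminals to the root costs at most $\gamma$ times the optimum. Busch et al. (FOCS 2023) obtained $\gamma=O(\log^7 n)$. Improving this was open even for planar graphs and graphs of bounded treewidth.

We construct USTs by perturbing shortest-path trees, building on a recent smoothed analysis of Dijkstra's algorithm. For planar and bounded-treewidth graphs with polynomially bounded weights, we obtain $\gamma=O(\log n\,(\log\log n)^4)$. This matches the $\Omega(\log n)$ lower bound up to the $\log\log n$ factors. For general graphs with arbitrary weights, we obtain $\gamma=O(\log^3 n)$.

## 1 Introduction

A network that sends messages from one server to changing sets of clients is easiest to operate if it always uses the same tree. Universal Steiner trees, introduced by Jia et al. [JLN+05], measure the price of this restriction.

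**Definition 1.1 (Universal Steiner Tree).** Let $G=(V,E,w)$ be a connected graph with root $r$. For $S\subseteq V$ containing $r$, let $\mathrm{OPT}(S)$ be the minimum weight of a tree in $G$ containing $S$. For a spanning tree $T\subseteq G$, let $T\{S\}$ be its minimal subtree containing $S$. Then $T$ is a *$\gamma$-approximate UST* if
$$w(T\{S\})\le\gamma\cdot \mathrm{OPT}(S)\qquad\text{for every such }S.$$

**Known Bounds.** If $T$ may use any edge of the metric closure, ratio $O(\log^2 n)$ is achievable in general [GHR06], and $O(\log n)$ for planar metrics [BLT14]. Requiring $T\subseteq G$ has proved much harder. Busch et al. [BDR+12] obtained $2^{O(\sqrt{\log n})}$ for general graphs and $O(\log^{18}n)$ for minor-free graphs. Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman [BCF+23] improved both to $O(\log^7 n)$. They also obtained $\tilde O(\Delta^7)\log n$ for doubling dimension $\Delta$.

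Filtser [Fil24] observes that nothing better than the general bound is known for minor-free or even planar graphs, and poses an improvement as an open problem. The same holds for bounded treewidth [FFI+24]. In the other direction, a UST gives an online Steiner tree algorithm. Hence $\gamma=\Omega(\log n)$ on diamond graphs [IW91], which are unweighted, planar, and of treewidth two.

The spanning constructions above use hierarchies of strong sparse partitions. Even if a tree respected the hierarchy of [BCF+23] without loss, the bound of [BDR+12, Lemma 5] would be $O(\log^5 n)$. (Fletcher and Hershkowitz [FH26] also study the passage from hierarchies to spanning trees. We were unable to consult their text.)

**Beyond Expected Stretch.** Random spanning trees with expected stretch $O(\log n)$ are now known [Haj26]. Such a tree is good in expectation for each fixed $S$, but not necessarily for a set chosen after seeing the tree.

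Dorkofikis, Haeupler, Probst Gutenberg, Roeyskoe, Sulser and Zöcklein [DHP+26] obtain low expected stretch by perturbing the graph at every scale and taking a shortest-path tree. Their key step is a gap lemma: memoryless noise separates the best route to the root from its competitors, so the routes of nearby vertices merge. This suggests a question:

> *Can a perturbation make shortest paths merge for all terminal sets at once?*

### 1.1 Our Contribution

We show that it can. Our first result removes four logarithmic factors from the bound of [BCF+23].

**Theorem 1.2.** *A randomized polynomial-time algorithm, given a connected rooted graph with positive integer weights, returns an $O(\log^3 n)$-approximate UST with high probability. For doubling dimension $\Delta\ge2$, it achieves ratio $O(\Delta^2\log^2\Delta\cdot\log n)$.*

Our second result settles the planar and bounded-treewidth cases up to powers of $\log\log n$.

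**Theorem 1.3.** *Every connected rooted planar graph with polynomially bounded positive integer weights has an $O(\log n\,(\log\log n)^4)$-approximate UST. For graphs of treewidth $t$ with such weights, the ratio is $O(t\log n\,(\log\log n)^4)$. For planar graphs and for fixed $t$, the tree can be computed in deterministic polynomial time.*

We do not determine the optimal ratio for general graphs. Theorem 1.2 remains a factor $\log n$ above the metric bound of [GHR06], and it is also our best bound for arbitrary minor-free graphs.

### 1.2 Technical Overview

**A First Attempt.** The perturbation of [DHP+26] lengthens edges cut by low-diameter decompositions. Consider a vertex with many neighbors, each having its own long path to the root. If a decomposition separates the vertex from its neighbors, the edges through which they could share a path become expensive. This is unlikely for a fixed star, but a UST must handle every star. We therefore use perturbations under which nearby vertices always have similar distances to the root.

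**Perturbing Roads.** For general graphs, we lay down vertex-disjoint paths, called *roads*, from large scales to small. Roads get random head starts with geometric tails, as in the random shifts of [MPX13]. Travel on large-scale roads is cheaper, as on the highways of [ABN08, AN19]. Distance labels never change once assigned. As a result, all smaller scales together disturb a given scale only by a bounded additive error.

**Counting Near-Ties.** A terminal can only enter a road that is nearly its best option. Filtser [Fil20] bounded the number of near-ties for independent shifts of fixed centers. Our roads block one another, so we need an adaptive version of the gap lemma [DHP+26, Lemma 5.3]. It rests on a monotonicity property: a road that nearly wins would have won had it started a few rounds earlier. The resulting tail bound holds jointly for many locations. A union bound over terminal sets then costs only ball-volume ratios, which telescope as in [FRT04].

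**Replacing Noise by Separators.** In a planar graph, we can build the tree in $O(\log n)$ generations so that a constant number of root paths surround each unfinished region. After each generation, we lengthen the unused edges. This creates the gap deterministically, and it forces nearby vertices onto the surrounding paths. The loss at a scale is governed by the number of generations spent near that scale, and these numbers also telescope.

## 2 Preliminaries

**Basic Notation.** The graph is connected, has $n\ge2$ vertices, and has positive integer weights. We write $d$ and $d_T$ for distances in $G$ and $T$ under the original weights, and $B(x,\rho)=\{y:d(x,y)\le\rho\}$. The *root path* of a vertex is its tree path to $r$. An *upward path* is a subpath of a root path, directed toward $r$. A function $f$ is *$K$-Lipschitz* if $|f(x)-f(y)|\le Kd(x,y)$. Doubling dimension $\Delta$ means that every ball is covered by $2^\Delta$ balls of half its radius.

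**Scales.** An integer $k\ge8$ is *admissible* if, for every $\rho>0$, each ball of radius $72k^2\rho$ contains at most $2^k$ vertices with pairwise distances greater than $2\rho$. Fix an admissible $k$. For $i\ge0$, set
$$\rho_i=(6k)^{i-1},\qquad K_i=2^{-i},\qquad \sigma_i=K_i\rho_i .$$
Thus $\sigma_{i+1}=3k\sigma_i$. Let $L$ be the least index with $\rho_L\ge\operatorname{diam}(G)$.

**Nets.** Scan the vertices in non-increasing order of $|B(\cdot,\rho_i)|$. Keep a vertex if it is at distance greater than $2\rho_i$ from all vertices kept so far. Let $N_i$ be the resulting set. The balls $B(x,\rho_i)$ for $x\in N_i$ are disjoint, and $N_0=V$. Every $v$ has a representative $\pi_i(v)\in N_i$ with
$$d(v,\pi_i(v))\le2\rho_i,\qquad |B(\pi_i(v),\rho_i)|\ge|B(v,\rho_i)|. \tag{1}$$

**Separators.** A graph is *$c$-separable* if the following holds for every rooted spanning tree and all nonnegative vertex weights: there are $c$ root paths whose removal leaves components of at most half the total weight. Planar graphs are $3$-separable, and the paths can be found in polynomial time [LT79, Tho04]. Graphs of treewidth $t$ are $(t+1)$-separable, because some bag of a tree decomposition is a balanced separator.

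## 3 Spanning Trees From Perturbed Roads

In this section, we give the algorithm for general graphs and reduce its cost to a count of roads. All statements in this section hold for every outcome of the random choices.

### 3.1 The Algorithm

We maintain a set $A$ of *settled* vertices with permanent labels $\ell$. Initially $A=\{r\}$ and $\ell(r)=0$. Levels run in the order $L,\dots,0$. Let $A_i$ be the settled set after level $i$, with $A_i=\{r\}$ for $i>L$. Define the $K_i$-Lipschitz function
$$h_i(x)=\min_{z\in A_i}\big(\ell(z)+K_i\,d(x,z)\big).$$
During level $i$, let $g(x)$ be the same minimum over the current set $A$. It never increases during the level, and it ends equal to $h_i(x)$.

At level $i$, the *route* of a vertex $y$ is a fixed shortest path from $y$ to a vertex attaining the minimum in $h_{i+1}(y)$. Along each edge $e$ of a route, $h_{i+1}$ drops by exactly $K_{i+1}w(e)$.

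A *road* consists of the vertices it has settled so far, a current route, and an *offer* $(y,\lambda)$. Its *class* is the level at which it was created. At level $i$, the *excess* of an offer is $\lambda-h_{i+1}(y)$. We *process* the offer of a class-$j$ road as follows.

- If $\lambda\ge g(y)$, the offer is *rejected*. The road keeps the offer and sleeps until the next level.
- Otherwise, $y$ joins $A$ and the road, with $\ell(y)=\lambda$. Its parent $p(y)$ is the next vertex on the road's current route. The offer becomes $\big(p(y),\ \lambda-K_{j+1}w(y,p(y))\big)$.

**Algorithm 1: PerturbedRoads.** For $i=L,\dots,0$:

1. Wake all existing roads. Each takes the route of the vertex in its offer.
2. For rounds $t=1,\dots,k$:
   - (a) While an awake road has excess at most $(k+t)\sigma_i$, process the offer of an awake road of minimum excess.
   - (b) For each $u\in N_i$ in a fixed order, run *trial* $(u,t)$, which *fires* independently with probability $p_t=2^{t-k}$. If it fires, create a road with the route of $u$ and the offer $(u,\ h_{i+1}(u)+(k+t)\sigma_i)$. Process its offers until one is rejected.
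3. While a road is awake, process the offer of an awake road of minimum excess.

Return the graph $T$ formed by the edges $\{y,p(y)\}$.

**Lemma 3.1.** *The algorithm is well defined, and for every $i\ge0$:*

1. *$h_i=\ell$ on $A_i$;*
2. *every offer $(y,\lambda)$ processed at level $i$ satisfies $\lambda\ge h_i(y)$;*
3. *$0\le h_i-h_{i+1}\le(2k+3)\sigma_i$.*

*Proof.* For $i>L$, the claims hold because $h_i=K_i\,d(\cdot,r)$. Let $i\le L$, and assume them for $i+1$.

By item 2, all offers have nonnegative excess at the start of level $i$. When the offer of a class-$j$ road advances along an edge $e$, its excess increases by
$$(K_{i+1}-K_{j+1})\,w(e). \tag{2}$$
This is zero for $j=i$ and at least $K_{i+2}w(e)$ for $j>i$. Hence offers are processed in non-decreasing order of excess.

Vertices of $A_{i+1}$ have $\ell-h_{i+1}=0$. So when $(y,\lambda)$ is processed, every settled $z$ satisfies $0\le\ell(z)-h_{i+1}(z)\le\lambda-h_{i+1}(y)$. Therefore
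$$\ell(z)\le\lambda+K_{i+1}d(y,z).$$
Taking $z=y$ shows that an offer to a settled vertex is rejected. Thus no vertex is settled twice, and no road runs past the end of its route.

An accepted offer also satisfies $\lambda<\ell(z)+K_id(y,z)$ for all settled $z$. So $\ell$ is $K_i$-Lipschitz on $A_i$, which is item 1. Item 2 follows from item 1 for accepted offers, and from $g\ge h_i$ for rejected offers.

Since $\ell\ge h_{i+1}$ on $A_i$, we have $h_i\ge h_{i+1}$. Every trial of round $k$ fires, so item 2 gives $h_i\le h_{i+1}+2k\sigma_i$ on $N_i$. Passing from $\pi_i(x)$ to $x$ adds at most $2\rho_i(K_i+K_{i+1})=3\sigma_i$. ∎

A vertex has the class of its road, and $r$ has class $\infty$.

**Lemma 3.2.** *$T$ is a spanning tree, and the vertices of each road form an upward path. Every vertex $y\ne r$ of class $j$ satisfies*
$$\ell(p(y))\le\ell(y)-K_{j+1}w(y,p(y)). \tag{3}$$
*Moreover, for every $i\ge0$,*
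$$h_i\le\ell\le h_i+\sigma_i\quad\text{on }V. \tag{4}$$

*Proof.* Distinct vertices are at distance at least $1$. So during level $0$, an unsettled vertex $u$ has $g(u)\ge h_1(u)+K_0-K_1=h_1(u)+\frac12$. Trial $(u,k)$ fires with excess $2k\sigma_0=\frac13$, and it settles $u$ if $u$ is still unsettled. Thus $A_0=V$ and $\ell=h_0$.

Summing Lemma 3.1(3) over the levels below $i$ gives $0\le\ell-h_i\le\frac{2k+3}{3k-1}\sigma_i\le\sigma_i$, which is (4).

The offer made just after $y$ is settled is either accepted eventually or rejected at level $0$. In both cases (3) holds. Labels strictly decrease along parent edges, so these edges form a spanning tree. A road moves only from a vertex to its parent, so its vertices form an upward path. ∎

### 3.2 Terminals Use Nearly Optimal Roads

Let $f_i(v)$ be the first vertex of class at least $i$ on the root path of $v$. Let $\mathcal R_i(S)$ be the set of class-$i$ roads that contain $f_i(v)$ for some $v\in S$.

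**Lemma 3.3.** *For every $S\ni r$,*
$$w(T\{S\})\le36k^2\sum_{i=0}^L\rho_i\,|\mathcal R_i(S)|.$$

*Proof.* Let $f=f_i(v)$. All vertices before $f$ on the root path have class below $i$. So (3) gives
$$\ell(f)+K_i\,d_T(v,f)\le\ell(v). \tag{5}$$
By (4), we also have $\ell(v)\le h_{i+1}(v)+\sigma_{i+1}\le\ell(f)+K_{i+1}d_T(v,f)+\sigma_{i+1}$. Together these give $d_T(v,f_i(v))\le\rho_{i+1}$.

Split the root path of each $v\in S$ into the segments from $f_i(v)$ to $f_{i+1}(v)$, for $0\le i\le L$. A nonempty $i$-th segment starts on a road of $\mathcal R_i(S)$ and has length at most $\rho_{i+2}=36k^2\rho_i$. Among the $i$-th segments starting on one road, the one starting lowest contains all the others. ∎

For a road $R$ of class $i$, define its *value* at $x$ by
$$\operatorname{val}_R(x)=\min_{(y,\lambda)}\big(\lambda+K_i\,d(x,y)\big).$$
The minimum is over the offers of $R$ processed at level $i$, including the rejected one. This function is $K_i$-Lipschitz. By Lemma 3.1(2), $\operatorname{val}_R\ge h_i$. Since $h_{i+1}\ge0$ and these offers have excess at least $(k+1)\sigma_i$, we also have $\operatorname{val}_R\ge9\sigma_i$.

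**Lemma 3.4.** *If $f_i(v)$ lies on a class-$i$ road $R$, then $\operatorname{val}_R(v)\le h_i(v)+6\sigma_i$.*

*Proof.* Let $f=f_i(v)$. By (4) and (5), $\ell(f)+K_id(v,f)\le h_i(v)+\sigma_i$. If $f$ was settled at level $i$, we are done.

Otherwise, let $(y,\lambda)$ be the offer of $R$ rejected at level $i$. Then $R$ later settles $y$ and continues to $f$, possibly with $f=y$. Writing $s=d_T(y,f)$, we have $\lambda=\ell(f)+K_{i+1}s$.

Suppose the offer covers length $s_j>0$ of this path during level $j<i$, ending at $y'$. The road eventually settles $y'$, so the label offered there is $\ell(y')$. By (4), its excess at level $j$ is at most $\sigma_{j+1}$. By (2), this excess is at least $K_{j+2}s_j$. Thus $s_j\le2\rho_{j+1}$, and summing over $j<i$ gives $s\le3\rho_i$. Therefore
$$\lambda+K_id(v,y)\le\ell(f)+K_id(v,f)+(K_i+K_{i+1})s\le h_i(v)+5.5\,\sigma_i.\qquad∎$$

Call a class-$i$ road *tight at $x$* if $\operatorname{val}_R(x)\le h_i(x)+12\sigma_i$. The road in Lemma 3.4 is tight at every vertex of $B(v,3\rho_i)$.

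## 4 Few Roads Are Tight

In this section, we bound the sum in Lemma 3.3 for all terminal sets simultaneously.

**Lemma 4.1.** *With high probability, every $S\ni r$ satisfies $\sum_i\rho_i|\mathcal R_i(S)|=O(\log(nk))\cdot\mathrm{OPT}(S)$.*

### 4.1 An Adaptive Gap Lemma

Let $Y_i(Z)$ be the number of class-$i$ roads that are tight at some vertex of $Z$.

**Lemma 4.2.** *Fix the execution before level $i$, and a set $Z$ of at most $m$ vertices. For every $s\ge0$,*
$$\Pr\Big[Y_i(Z)\ge2^{14}\big(m(2+\ln 3k)+s\big)\Big]\le e^{-s}.$$

*Proof.* Write $\sigma=\sigma_i$ and $Y=Y_i(Z)$. Just before trial $(u,t)$, let $\operatorname{val}_{u,t}$ be the value function of the road that the trial would create. It is determined by the earlier trials.

*Monotonicity.* This road would offer $h_{i+1}(y)+(k+t)\sigma$ to the vertices $y$ on the route of $u$. It would stop at the first $y$ for which that number is at least $g(y)$. Here $g$ can be evaluated before the trial, since the road's own earlier vertices have larger labels and cannot cause a rejection.

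In a later round, the offers are larger and $g$ is no larger, so the road stops no later. Hence, for $t'<t$,
$$\operatorname{val}_{u,t'}\le\operatorname{val}_{u,t}-(t-t')\sigma. \tag{6}$$

*Guessing the optimum.* For each $x\in Z$, fix $q_x\in\{0,\dots,2k+3\}$ and put $\theta_x=h_{i+1}(x)+q_x\sigma$. Call this guess *correct* if $\theta_x\le h_i(x)<\theta_x+\sigma$ for all $x\in Z$. There are at most $(3k)^m$ guesses, and by Lemma 3.1(3) one of them is correct.

For a fixed guess, call a trial

- *close* if $\operatorname{val}_{u,t}(x)<\theta_x+13\sigma$ for some $x\in Z$;
- *fatal* if $\operatorname{val}_{u,t}(x)<\theta_x$ for some $x\in Z$.

If the guess is correct, then no fatal trial fires, because every road has value at least $h_i$. Also, every road counted by $Y$ then comes from a close trial.

*Comparing intensities.* Let $\Lambda_c$ and $\Lambda_f$ be the sums of $p_t$ over all close and all fatal trials, whether or not they fire. We claim that always
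$$\Lambda_c\le2^{13}\Lambda_f+2^{14}m. \tag{7}$$
If $(u,t)$ is close and $t>13$, then $(u,t-13)$ is fatal by (6), and $p_t=2^{13}p_{t-13}$. This gives the first term.

For the rounds $t\le13$, it suffices to show that for each $x\in Z$, at most $2^k$ vertices $u\in N_i$ have a trial that is close because of $x$. Such a trial has an offer $(y,\lambda)$ with
$$h_{i+1}(x)+K_{i+1}d(x,y)\le\lambda+K_id(x,y)<h_{i+1}(x)+4k\sigma,$$
so $d(x,y)<8k\rho_i$. If the route of $u$ ends at $z$, then Lemma 3.1 gives
$$\ell(z)+K_{i+1}d(u,z)=h_{i+1}(u)\le h_{i+2}(u)+\sigma_{i+2}\le\ell(z)+K_{i+2}d(u,z)+\sigma_{i+2}.$$
The route therefore has length at most $\rho_{i+2}=36k^2\rho_i$. It contains $y$, so $u\in B(x,72k^2\rho_i)$. Admissibility now proves (7).

*A supermartingale.* Put $\eta=2^{-13}$. Assign to each trial a factor, with $p=p_t$:

| Trial | Fires | Does not fire |
|---|---|---|
| not close | $1$ | $1$ |
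| close, not fatal | $(1+\eta)e^{-\eta p}$ | $e^{-\eta p}$ |
| fatal | $0$ | $e^{p-\eta p}$ |

The type of a trial is known before its coin is tossed. Since $(1+\eta p)e^{-\eta p}\le1$ and $(1-p)e^{p}\le1$, each factor has conditional expectation at most $1$. So the product of all factors has expectation at most $1$.

If the guess is correct, (7) shows that this product is at least
$$(1+\eta)^Ye^{\Lambda_f-\eta\Lambda_c}\ge e^{\eta Y/2-2m}.$$
By Markov's inequality, the guess is correct and $Y\ge b$ with probability at most $e^{2m-\eta b/2}$. A union bound over the guesses finishes the proof. ∎

### 4.2 All Terminal Sets at Once

*Proof of Lemma 4.1.* For $x,x'\in N_i$, define
$$q_i(x,x')=\frac1{2n}+\frac{\mathbb 1[d(x,x')\le6\rho_i]}{2}\cdot\frac{|B(x',\rho_i)|}{|B(x,7\rho_i)|}.$$
The balls $B(x',\rho_i)$ are disjoint, so $\sum_{x'}q_i(x,x')\le1$. For a sequence $\mathbf x=(x_1,\dots,x_m)$ in $N_i$, put
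$$I(\mathbf x)=\ln n+\sum_{a<m}\ln\frac1{q_i(x_a,x_{a+1})}.$$
For each $m$, the numbers $e^{-I(\mathbf x)}$ sum to at most $1$. Apply Lemma 4.2 with $s=I(\mathbf x)+m+C\ln n$, where $C$ is any constant. With probability at least $1-n^{-C}$, all sequences of all lengths satisfy
$$Y_i(\{x_1,\dots,x_m\})=O\big(m\ln k+I(\mathbf x)\big). \tag{8}$$
There are $O(n^2\log n)$ levels for which $\rho_i$ is within a factor $n$ of some edge weight. We assume (8) at all of them, which holds with high probability.

Fix $S\ne\{r\}$, and let $Q$ be an optimal Steiner tree for $S$, of weight $W$. We split the levels into three ranges.

*Levels with $\rho_i\le W/n$.* Roads are vertex-disjoint, so $|\mathcal R_i(S)|\le n$. These levels contribute at most $2W$ in total.

*Levels with $\rho_i>W$.* Every $v\in S$ has $h_i(v)\le K_id(v,r)\le\sigma_i$. By Lemma 3.4, a road in $\mathcal R_i(S)$ would have value at most $7\sigma_i$ at some terminal. Values are at least $9\sigma_i$, so $\mathcal R_i(S)$ is empty.

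*Levels with $W/n<\rho_i\le W$.* Here $\rho=\rho_i$ is within a factor $n$ of the heaviest edge of $Q$, so (8) holds.

Follow an Euler tour of $Q$ from $r$ at unit speed. Let $z(t)$ be the last vertex reached by time $t$, with $z(t)=r$ for $t\ge2W$. Let $m=\lceil2W/\rho\rceil+1\le4W/\rho$. For an offset $o\in[0,\rho)$ and $1\le a\le m$, put
$$z_a=z\big(o+(a-1)\rho\big),\qquad x_a=\pi_i(z_a).$$
Every terminal is within $\rho$ of some $z_a$, and hence within $3\rho$ of $x_a$. Thus $|\mathcal R_i(S)|\le Y_i(\{x_1,\dots,x_m\})$.

To bound $I(\mathbf x)$, let $F_i(v)=\ln\big(|B(v,11\rho)|/|B(v,\rho)|\big)$. Let $J_i$ be the number of edges of $Q$ heavier than $\rho$. There are two kinds of steps.

- If $d(z_a,z_{a+1})\le2\rho$, then $d(x_a,x_{a+1})\le6\rho$ and $B(x_a,7\rho)\subseteq B(z_{a+1},11\rho)$. By (1), the step contributes at most $\ln2+F_i(z_{a+1})$.
- Otherwise, the tour finishes traversing an edge heavier than $\rho$ between the two samples. There are at most $2J_i$ such steps, and each contributes at most $\ln 2n$.

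By averaging, some offset satisfies $\rho\sum_aF_i(z_a)\le\int_0^{4W}F_i(z(t))\,dt$. For this offset, (8) gives
$$\rho_i|\mathcal R_i(S)|=O\Big(W\ln k+\rho_i(1+J_i)\ln n+\int_0^{4W}F_i(z(t))\,dt\Big).$$

We now sum over this range, which has at most $1+\ln n/\ln 6k$ levels. The first terms sum to $O(W\log(nk))$. Geometric summation gives $\sum_i\rho_i\le2W$ and $\sum_i\rho_iJ_i\le\sum_{e\in Q}2w(e)=2W$. Finally, $11\rho_i\le\rho_{i+1}$ implies $\sum_iF_i(v)\le\ln n$ for every $v$. ∎

## 5 USTs From Root-Path Separators

In this section, we analyze a deterministic perturbation. The argument is independent of Sections 3 and 4.

**Lemma 5.1.** *Every connected, unweighted, $c$-separable rooted graph has an $O(c\log n\,(\log\log n)^4)$-approximate UST.*

### 5.1 The Perturbation

Let $M=\max\{\lceil\log_2n\rceil+1,\ M_0\}$, where $M_0$ is a large absolute constant. Put
$$\varepsilon=1/\log_2M,\qquad\varphi(x)=x^{-\varepsilon},$$
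so that $\varphi(Mx)=\varphi(x)/2$. Let $H_q$ be the $q$-th harmonic number, with $H_0=0$, and let $H=H_{M+1}=\Theta(\log M)$.

We build trees $\{r\}=T_0\subseteq T_1\subseteq\dots\subseteq T_M=T$ and edge weights $0=w_{-1}\le w_0\le\dots\le w_M$. For an edge $e=\{u,v\}$, let
$$\delta_j(e)=1+\min\{d(u,T_j),d(v,T_j)\},\qquad \kappa_j(e,a)=\big|\{0\le g\le j:\delta_g(e)\le M^a\}\big|.$$
Thus $\kappa_j(e,a)$ counts the generations for which the tree has been within about $M^a$ of $e$.

**Algorithm 2: PerturbedSeparators.** For $j=0,\dots,M$:

1. Set $w_j(e)=w_{j-1}(e)$ for $e\in T_j$. For every other edge, set $w_j(e)=\sum_{a\ge0}2^{-a}H_{\kappa_j(e,a)}$.
2. If $j<M$, extend $T_j$ to a shortest-path tree of $(G,w_j)$ rooted at $r$. Obtain $T_{j+1}$ by adding root paths of this tree to $T_j$, chosen as in Claim 5.2.

The extension exists by induction, since step 1 increases weights only outside $T_j$.

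Write $\partial X$ for the set of neighbors of $X$ outside $X$. The following claim is a version of the standard device of balancing both a region and its boundary, as in [Tho04]. We prove it in Appendix A.

**Claim 5.2.** *The root paths can be chosen so that $T_M$ spans $G$ and, for each $j<M$ and each component $X$ of $G-V(T_j)$, at most $6c$ root paths of $T_{j+1}$ cover $V(T_{j+1})\cap(X\cup\partial X)$.*

Let $D_j(v)$ be the $w_j$-distance from $v$ to $r$, and let $D=D_M$. Tree edges keep their weights, so
$$D_g(v)=D(v)\qquad\text{for }v\in T_j\text{ and }g\ge j-1. \tag{9}$$
The first nonzero term in the sum defining $w_j(e)$ has $2^{-a}\in[\varphi(\delta_j(e))/2,\ \varphi(\delta_j(e))]$. Since $\delta_j(e)$ is non-increasing in $j$, it follows that
$$w_j(e)\le2H\varphi(\delta_j(e))\ \text{ for all }e,\qquad w_j(e)\ge\tfrac12\varphi(\delta_j(e))\ \text{ for }e\notin T_j. \tag{10}$$

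### 5.2 Perturbed Distances Are Stable

**Lemma 5.3.** *Let $\rho\ge1$.*

1. *If $d(v,T_j)\le\rho$, then $0\le D(v)-D_{j-1}(v)=O(H\rho\varphi(\rho))$.*
2. *If $d(u,v)\le\rho$, then $|D(u)-D(v)|=O(H\rho\varphi(\rho))$.*

*Proof.* For item 1, nonnegativity holds because weights only increase. Let $P$ be a shortest path in $G$ from $v$ to $T_j$, and put $s=\rho/M$. For $j\le g\le M$, let $y_g$ be the first vertex of $P$ within distance $s$ of $T_g$. Let $P_g$ be a shortest path from $y_g$ to $T_g$, ending at $a_g$. The vertices $y_g$ move toward $v$ as $g$ increases, and $y_M=a_M=v$.

The edges of $P_g$ have $\delta_g$-values $|P_g|,\dots,1$. By (10),
$$w_g(P_g)\le2H\sum_{1\le q\le s}\varphi(q)\le4Hs\varphi(s)=8H\rho\varphi(\rho)/M.$$
Every edge of $P$ before $y_g$ has $\delta_g>s$, and hence $w_g$-weight at most $4H\varphi(\rho)$.

For $g<M$, consider the walk from $a_{g+1}$ through $y_{g+1}$ and $y_g$ to $a_g$. By (9) and $w_g\le w_{g+1}$,
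$$D(a_{g+1})-D(a_g)=D_g(a_{g+1})-D_g(a_g)\le\frac{16H\rho\varphi(\rho)}M+4H\varphi(\rho)\,d(y_{g+1},y_g).$$
These bounds sum to $O(H\rho\varphi(\rho))$. The walk from $v$ through $y_j$ to $a_j$ likewise gives
$$D(a_j)=D_{j-1}(a_j)\le D_{j-1}(v)+O(H\rho\varphi(\rho)).$$
This proves item 1.

For item 2, let $j$ be least with $d(u,T_j)\le2\rho$. Item 1 applies to both $u$ and $v$ with radius $3\rho$. It remains to compare $D_{j-1}(u)$ and $D_{j-1}(v)$. Both vanish if $j=0$. Otherwise, all edges of a shortest $u$–$v$ path have $\delta_{j-1}>\rho$, so this path has $w_{j-1}$-weight at most $2H\rho\varphi(\rho)$. ∎

**Lemma 5.4.** *If $y'$ is an ancestor of $y$ in $T$, then $d_T(y,y')=O(H^2)\,d(y,y')$.*

*Proof.* We use the following implication, for $b\ge0$ and $\rho,s>0$:
$$s\,\varphi(b+s)=O(H)\,\rho\,\varphi(b+\rho)\quad\Longrightarrow\quad s=O(H\rho). \tag{11}$$
Indeed, if $s\ge\rho$, then $\varphi(b+s)\ge(s/\rho)^{-\varepsilon}\varphi(b+\rho)$. So $(s/\rho)^{1-\varepsilon}=O(H)$, and $H^{1/(1-\varepsilon)}=O(H)$.

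Assume $\rho=d(y,y')\ge1$. Let $j$ be least with $y'\in T_j$. Let $z$ be the first vertex of $T_j$ on the root path of $y$, and put $s=d_T(y,z)$. The edges between $y$ and $z$ lie outside $T_j$ and have $\delta_j\le s$. If $s>0$, then (10) and Lemma 5.3 give
$$\tfrac12s\varphi(s)\le D(y)-D(y')=O(H\rho\varphi(\rho)).$$
Thus $s=O(H\rho)$. If $z=y'$, we are done.

Otherwise $j\ge1$. Put $\rho'=d(z,y')=O(H\rho)$, $s'=d_T(z,y')$, and $b=d(z,T_{j-1})$. The edges between $z$ and $y'$ lie outside $T_{j-1}$ and have $\delta_{j-1}\le b+s'$. So
$$D(z)-D(y')\ge\tfrac12s'\varphi(b+s').$$
We claim that also $D(z)-D(y')=O(H)\,\rho'\varphi(b+\rho')$. If $b\le2\rho'$, this follows from Lemma 5.3(2). If $b>2\rho'$, all edges of a shortest $z$–$y'$ path have $\delta_{j-1}\ge b/2$, and the claim follows from (9) and (10).

Now (11) gives $s'=O(H\rho')=O(H^2\rho)$. ∎

### 5.3 Nearby Paths Merge

Let $\tau(x,\rho)$ be the least $j$ with $d(x,T_j)\le\rho$. For a large absolute constant $C_0$, define
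$$\mu(x,\rho)=\tau(x,\rho)-\tau(x,M^4\rho)+1,\qquad\alpha(x,\rho)=C_0H^3\mu(x,\rho).$$
Note that $1\le\mu(x,\rho)\le M+1$.

**Lemma 5.5.** *For $\rho\ge1$, at most $6c$ edge-disjoint upward paths of length at least $\rho\,\alpha(x,\rho)$ start in $B(x,\rho)$.*

*Proof.* Write $j=\tau(x,\rho)$ and $\mu=\mu(x,\rho)$. We first show that the root path of any $v\in B(x,\rho)$ reaches $T_j$ within $O(H\mu\rho)$ edges.

Let $b$ be the number of its edges outside $T_j$, capped at $\lfloor M^2\rho\rfloor$. Let $a$ be least with $M^a\ge2M^2\rho$, so that $M^a\le2M^3\rho$. Consider one of the first $b$ edges $e$. It has $\delta_j(e)\le b+2\rho\le M^a$, so $\kappa_j(e,a)=\kappa_{j-1}(e,a)+1$.

Moreover, $\delta_g(e)\le M^a$ implies $d(x,T_g)\le\rho+b+M^a\le M^4\rho$. Thus $\kappa_j(e,a)\le\mu$, and
$$w_j(e)-w_{j-1}(e)\ge\frac{2^{-a}}{\mu}\ge\frac{\varphi(\rho)}{16\mu}.$$
The root path of $v$ has $w_M$-weight $D(v)$ and $w_{j-1}$-weight at least $D_{j-1}(v)$. Hence Lemma 5.3(1), with radius $2\rho$, gives
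$$\frac{b\,\varphi(\rho)}{16\mu}\le D(v)-D_{j-1}(v)=O(H\rho\varphi(\rho)).$$
So $b=O(H\mu\rho)$. For large $M_0$, this is below the cap, which proves the first step.

If $j\ge1$, the ball $B(x,\rho)$ lies in one component $X$ of $G-V(T_{j-1})$. Root paths from the ball first meet $T_j$ in $X\cup\partial X$. By Claim 5.2, these meeting points lie on at most $6c$ root paths. If $j=0$, they all equal $r$.

Among any $6c+1$ paths from the ball, two therefore meet $T_j$ at vertices $y,y'$ on a common root path, say with $y'$ equal to or above $y$. We have $d(y,y')=O(H\mu\rho)$. By Lemma 5.4, both paths reach $y'$ within $O(H^3\mu\rho)$ edges. For large $C_0$, two paths of length at least $\rho\,\alpha(x,\rho)$ both continue past $y'$, and so share an edge. ∎

*Proof of Lemma 5.1.* Let $Q$ be an optimal Steiner tree for $S$, with $W\ge1$ edges. Add the root paths of the terminals one at a time. This splits $T\{S\}$ into edge-disjoint upward paths, one of length $s_v\ge0$ starting at each $v\in S\setminus\{r\}$.

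There are at most $W$ such terminals. Those with $s_v<\alpha(v,1)$ contribute $O(H^3M)\,W$ in total.

For every other terminal $v$, let its *scale* be the largest power of two $\rho\ge1$ with $\rho\,\alpha(v,\rho)\le s_v$. Then $s_v<2\rho\,\alpha(v,2\rho)$. Lemma 5.4 gives $s_v\le d_T(v,r)=O(H^2W)$, so $\rho\le W$ for large $C_0$.

At least $\rho/2$ vertices of $Q$ lie in $B(v,\rho/2)$. Distribute $s_v$ equally among them. Each such vertex $u$ receives at most
$$4\alpha(v,2\rho)\le4C_0H^3\big(\tau(u,\rho)-\tau(u,3M^4\rho)+1\big), \tag{12}$$
because $B(u,\rho)\subseteq B(v,2\rho)$ and $B(v,2M^4\rho)\subseteq B(u,3M^4\rho)$.

At most $6c$ terminals of scale $\rho$ charge a given $u$. To see this, let $x$ be the one with the least $\alpha(x,\rho)$. All of them lie in $B(x,\rho)$ and have paths of length at least $\rho\,\alpha(x,\rho)$, so Lemma 5.5 applies.

Finally, $\tau(u,\cdot)$ is non-increasing with values in $[0,M]$. Each radius lies in $O(\log M)$ of the intervals $[\rho,3M^4\rho]$ with $\rho$ a power of two, and there are at most $M$ scales. So the bracket in (12) sums to $O(M\log M)$ over all scales. Each of the $W+1$ vertices of $Q$ therefore receives $O(cH^3M\log M)=O(cM\log^4M)$ in total. ∎

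## 6 Proof of the Main Theorems

*Proof of Theorem 1.2.* By Lemmas 3.3 and 4.1, Algorithm 1 returns an $O(k^2\log(nk))$-approximate UST with high probability, for every admissible $k$. The choice $k=\max\{8,\lceil\log_2n\rceil\}$ is always admissible and gives $O(\log^3n)$.

In doubling dimension $\Delta$, a ball of radius $72k^2\rho$ is covered by $2^{\Delta\lceil\log_2(72k^2)\rceil}$ balls of radius $\rho$. None of these contains two vertices at distance greater than $2\rho$. So some $k=O(\Delta\log\Delta)$ is admissible. Using the smaller of the two choices of $k$ gives the second bound.

There are $O(1+\log\operatorname{diam}(G))$ levels and at most $nk$ trials per level. Each road is rejected at most once per level, and $n-1$ offers are accepted in total. All labels are rationals of polynomial bit length. The running time is therefore polynomial. ∎

*Proof of Theorem 1.3.* Subdivide each edge $e$ into $w(e)$ unit edges. The new graph has $n^{O(1)}$ vertices. It is planar if $G$ is planar, and it has treewidth at most $\max\{t,2\}$ if $G$ has treewidth $t$. Apply Lemma 5.1 with $c=3$ or $c=O(t)$, respectively.

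Keep the edges of $G$ whose entire subdivision lies in the resulting tree. They form a spanning tree of $G$, and $w(T\{S\})$ and $\mathrm{OPT}(S)$ are unchanged for every $S\subseteq V$.

The series defining $w_j$ has a geometric tail once $M^a\ge n^{O(1)}$, so it can be evaluated exactly. The rest of Algorithm 2 consists of polynomially many shortest-path and separator computations. ∎

## References

- [ABN08] I. Abraham, Y. Bartal, O. Neiman. Nearly tight low stretch spanning trees. FOCS 2008.
- [AN19] I. Abraham, O. Neiman. Using petal-decompositions to build a low stretch spanning tree. SIAM J. Comput., 2019.
- [BCF+23] C. Busch, D. Q. Chen, A. Filtser, D. Hathcock, D E. Hershkowitz, R. Rajaraman. One tree to rule them all: poly-logarithmic universal Steiner tree. FOCS 2023. arXiv:2308.01199.
- [BDR+12] C. Busch, C. Dutta, J. Radhakrishnan, R. Rajaraman, S. Srinivasagopalan. On strong graph partitions and universal Steiner trees. arXiv:1111.4766. Conference version in FOCS 2012.
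- [BLT14] C. Busch, R. LaFortune, S. Tirthapura. Sparse covers for planar graphs and graphs that exclude a fixed minor. Algorithmica, 2014.
- [DHP+26] I. Dorkofikis, B. Haeupler, M. Probst Gutenberg, A. Roeyskoe, A. Sulser, G. Zöcklein. Low-stretch spanning trees via smoothed analysis of Dijkstra's algorithm. arXiv:2609.35136.
- [FFI+24] A. Filtser, T. Friedrich, D. Issac, N. Kumar, H. Le, N. Mallek, Z. Zeif. Optimal padded decomposition for bounded treewidth graphs. arXiv:2407.12230.
- [FH26] W. Fletcher, D E. Hershkowitz. Spanning tree embeddings are not much harder than hierarchical partitions. 2026.
- [Fil20] A. Filtser. Scattering and sparse partitions, and their applications. ICALP 2020.
- [Fil24] A. Filtser. On sparse covers of minor free graphs, low dimensional metric embeddings, and other applications. arXiv:2401.14060.
- [FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. J. Comput. Syst. Sci., 2004.
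- [GHR06] A. Gupta, M. Hajiaghayi, H. Räcke. Oblivious network design. SODA 2006.
- [Haj26] M. Hajiaghayi. Logarithmic embeddings into probabilistic spanning trees for distances and capacities. arXiv:2611.05189.
- [IW91] M. Imase, B. Waxman. Dynamic Steiner tree problem. SIAM J. Discrete Math., 1991.
- [JLN+05] L. Jia, G. Lin, G. Noubir, R. Rajaraman, R. Sundaram. Universal approximations for TSP, Steiner tree, and set cover. STOC 2005.
- [LT79] R. Lipton, R. Tarjan. A separator theorem for planar graphs. SIAM J. Appl. Math., 1979.
- [MPX13] G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
- [Tho04] M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. J. ACM, 2004.

## A Deferred Proofs

*Proof of Claim 5.2.* For each component $X$ of $G-V(T_j)$, we maintain a set $Z_X$ of at most $4c$ vertices of $T_j$ whose root paths cover $\partial X$. Initially $Z_X=\{r\}$.

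Let $T'$ be the shortest-path tree extending $T_j$. A root path of $T'$ meets at most one component of $G-V(T_j)$, because it stays in $T_j$ after reaching it.

For each $X$, apply separability to $T'$ twice: once with unit weights on $X$, and once with unit weights on $Z_X$. All other weights are zero. Call the two unions of root paths $\Sigma_1$ and $\Sigma_2$. If one of these $2c$ paths starts in a component other than $X$, shorten it to its part in $T_j$. This does not change its intersection with $X\cup\partial X$. Add the resulting paths to the tree.

Paths chosen for other components avoid $X$. So the $2c$ paths chosen for $X$, together with the root paths of $Z_X$, cover $V(T_{j+1})\cap(X\cup\partial X)$. This is the required cover by $6c$ paths.

Let $X'\subseteq X$ be a component of $G-V(T_{j+1})$. It avoids $\Sigma_1$, so $|X'|\le|X|/2$. Hence $T_M$ spans $G$.

It remains to define $Z_{X'}$. The set $X'$ lies in a component $Y$ of $G-\Sigma_2$, and $|Y\cap Z_X|\le2c$. Consider $y\in\partial X'$ that is not on the $2c$ paths chosen for $X$. Then $y\in\partial X\cap Y$, so $y$ is on the root path of some $z\in Z_X$. Since $\Sigma_2$ is closed under taking ancestors and $y\notin\Sigma_2$, the tree path from $z$ to $y$ avoids $\Sigma_2$. Thus $z\in Y$.

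We may therefore let $Z_{X'}$ consist of $Y\cap Z_X$ and the starting vertices of the $2c$ chosen paths. This set has at most $4c$ vertices. ∎
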